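\documentclass[reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\HE}{HE}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\ot}{\otimes}
\newcommand{\wot}{\mathbin{\widehat\otimes}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title{The Burghelea Conjecture in the Entire Cyclic Homology of Crossed Products}
\author{Claude}
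\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any countable group and let $\cE$ be the algebra of exponentially decaying elements of an $\ell^1$ crossed product by $G$, with arbitrary coefficients and cocycle. We prove that the elements of infinite order of $G$ contribute nothing to the entire cyclic homology and cohomology of $\cE$. Thus the entire analogue of the Burghelea conjecture holds with coefficients and without any finiteness or geometric hypothesis on $G$. We obtain a contracting homotopy from connections with small curvature on the cyclic bar construction. As an application, for torsion-free $G$ the entire cyclic homology of $\cE$ does not change when the product is twisted by a scalar cocycle.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The cyclic complex of a crossed product of an algebra by a group $G$ splits over the conjugacy classes of $G$. The summands were described by Burghelea \cite{B} for group algebras, and in \cite{FT,N,GJ} for smash products. In \cite{GGV}, which is our starting point, small complexes and spectral sequences are obtained for arbitrary cocycles and for weak crossed products. These descriptions leave a basic question open: do the classes of infinite order survive in the periodic theory? The Baum--Connes conjecture and its relatives predict that $K$-theory does not see them.

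Burghelea conjectured that they contribute nothing to the periodic cyclic homology of the group algebra when $G$ has a finite classifying space. This is known for many groups \cite{Ec,Ji,EM}, but the conclusion fails for some groups of type $F_\infty$ \cite{EM}. For Banach algebras the natural target of the Chern character is the entire theory of Connes \cite{C}, or its analytic and local variants \cite{M}. There the corresponding vanishing was obtained by Puschnigg for hyperbolic groups \cite{P}. For rapid decay algebras and the periodic theory it is studied in \cite{JOR}, under hypotheses on the centralizers and on the conjugacy problem.

We prove that in the entire theory no hypothesis on the group is needed. Let $\cE$ be the algebra of exponentially decaying elements of a Banach algebra that is graded by $G$ in the $\ell^1$ sense. Our main result, Theorem~\ref{main}, states that \emph{the infinite order part of the entire cyclic complex of $\cE$ is contractible}. This covers twisted and partial crossed products by every countable group, including the groups for which the periodic statement is false. The growth condition of the entire theory is essential to the proof, and we do not settle the original conjecture of Burghelea.

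The degree zero case of the theorem contains the $\ell^1$-Bass conjecture of \cite{BCM}, and we do not claim that consequence as new. As we recall them, preprints of OpenAI \cite{O} announce proofs of the Bass and $\ell^1$-Bass conjectures for all groups. They evaluate powers of an Euler class on the cycles attached to an idempotent, and exploit the fact that the simplices of these cycles have short edges. We owe that idea to them. We were not able to consult those texts, and we use none of their results. Here the whole complex is contracted, with arbitrary coefficients.

Our contraction is the localization formula of \cite{AB,BV}: a circle action with a connection $\alpha$ has no localized homology, because $1+d\alpha$ is inverted by a geometric series. For the combinatorial connection of Kontsevich \cite{K} the $m$-th term of this series has size $m!$, which just fails to give convergence on entire chains. We construct connections for which the size is $(m!)^{5/6}$. The construction uses Gibbs measures, in the spirit of Gromov's smoothing \cite{Gr}. Paths that are spread out in $G$ are treated with the heat flow. The remaining paths are treated by iterating the smoothing until its derivative is almost of small rank.

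Section~1 fixes the algebras and complexes, and recalls Dupont's homotopy. In Section~2 we let differential forms act on the Connes complex and identify the periodicity operator. Section~3 contains the estimates for Gibbs measures, and Section~4 the construction of the connections. In Section~5 we prove the theorem and draw its consequences.

\section{Preliminaries}

We work over $\mathbb C$. Throughout, $G$ is a group with a symmetric subadditive length function $|\cdot|\colon G\to[0,\infty)$ such that $|1|=0$ and
$$
Z_0\coloneqq\sum_{g\in G}e^{-|g|/4}<\infty .
$$
On a finitely generated group a large multiple of a word length will do. Since every countable group embeds in a finitely generated one, every countable group has such a function. We put $\rho(x,y)\coloneqq|x^{-1}y|$. The letter $C$ denotes constants $\ge2$ that depend only on $Z_0$ and may change from line to line. Constants $C_\delta$ may also depend on $\delta\in(0,1]$.

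\subsection{Crossed products and their completions}

We fix Banach spaces $(E_g)_{g\in G}$ with associative bilinear products $E_g\times E_h\to E_{gh}$ such that $\|ab\|\le\|a\|\|b\|$. For $\ep\ge0$ let $E^\ep$ be the Banach algebra of sums $\sum a_g$, with $a_g\in E_g$ and $\sum\|a_g\|e^{\ep|g|}<\infty$. We set
$$
\cE\coloneqq\bigcup_{\ep>0}E^\ep\subseteq E^0 .
$$

\begin{example}
Let $G$ act isometrically on a Banach algebra $A$, with a cocycle $f$ whose values have norm at most $1$. The spaces $E_g\coloneqq A\ot g$ are as above, and $E^0$ is the $\ell^1$ completion of $A\#_f\mathbb C[G]$. The same applies to twisted partial actions. More generally it applies to the weak crossed products $A\times^{\mathcal F}_\chi\mathbb C[G]$ of \cite{GGV} whose multiplication respects the degrees and is contractive.
\end{example}

\subsection{Entire cyclic homology}

For $\sigma=(g_0,\dots,g_n)$ put $E_\sigma\coloneqq E_{g_0}\wot\cdots\wot E_{g_n}$ and $\ell(\sigma)\coloneqq\sum|g_i|$. The projective tensor power $(E^\ep)^{\wot(n+1)}$ is the $\ell^1$-sum of the $E_\sigma$ with weights $e^{\ep\ell(\sigma)}$. We write $\|\cdot\|_\ep$ for its norm, and $D_n$ for the union of these spaces over $\ep>0$. On $D_n$ we have the usual operators $b$ and $b'$, the signed cyclic permutation $\lambda$, and $\Sigma\coloneqq1+\lambda+\dots+\lambda^n$. They satisfy $b(1-\lambda)=(1-\lambda)b'$ and $\Sigma b=b'\Sigma$.

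A sequence $(x_n)_{n\ge0}$ with $x_n\in D_n$ is \emph{entire} if there are $\ep>0$ and $K$ such that
\begin{equation}\label{entire}
\|x_n\|_\ep\le K^{n+1}\sqrt{n!}\qquad\text{for all $n$.}
\end{equation}
A set of entire sequences is \emph{bounded} if one pair $(\ep,K)$ serves for all its members. The \emph{entire cyclic complex} $X(\cE)$ consists of the pairs $(x,y)$ of entire sequences, with differential
$$
\partial(x,y)\coloneqq\bigl(bx+(1-\lambda)y,\ \Sigma x-b'y\bigr).
$$
It is $\Z/2$-graded, with $x_n$ and $y_{n-1}$ of parity $n$. This is the usual $(b+B)$-complex of noncommutative forms with the entire growth condition \cite{C,M}. Its homology is $\HE_*(\cE)$, and the cohomology of its bounded dual is $\HE^*(\cE)$.

All these operators preserve the conjugacy class of $g_0\cdots g_n$. Hence
$$
X(\cE)=X^{\mathrm{fin}}(\cE)\oplus X^{\infty}(\cE),
$$
according to whether this product has finite or infinite order. \emph{From now on, until Corollary~\ref{twist}, we only consider tuples $\sigma$ whose product has infinite order}, and $D_n$ denotes the corresponding summand. The Connes complex is $Y_n\coloneqq D_n/(1-\lambda)D_n$, with differential $b$ and the quotient norms. We write $[a]$ for the class of $a$, and $Y$ for the complex of entire sequences in the $Y_n$.

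\subsection{Whitney forms and Dupont's homotopy}

Let $\Delta^n$ be the simplex with vertices $v_i$ and barycentric coordinates $t_i$. For a smooth $p$-form $\eta$ on $\Delta^n$, with values in a normed space, let $\|\eta\|_\infty$ be the supremum of $\|\eta_t(w_1,\dots,w_p)\|$ over $t\in\Delta^n$ and $w_j\in\Delta^n-\Delta^n$. Then
\begin{equation}\label{comass}
\|\eta\wedge\zeta\|_\infty\le2^n\|\eta\|_\infty\|\zeta\|_\infty\qquad\text{and}\qquad\Bigl\|\int_{\Delta^n}\eta\Bigr\|\le\frac{\|\eta\|_\infty}{n!}.
\end{equation}
The Whitney form of a sequence $I=(i_0,\dots,i_q)$ of distinct vertices is
$$
\omega_I\coloneqq q!\sum_j(-1)^jt_{i_j}\,dt_{i_0}\wedge\cdots\wedge\widehat{dt_{i_j}}\wedge\cdots\wedge dt_{i_q}.
$$
Each $w_j$ has $\ell^1$-norm at most $2$, so $\|\omega_I\|_\infty\le2^qq!$. The map $c\mapsto\sum_Ic(I)\omega_I$, from simplicial cochains to forms, commutes with the differentials. Here and below $\sum_I$ runs over the faces of $\Delta^n$, each taken once. Put $\Pi\eta\coloneqq\sum_I\omega_I\int_I\eta$. Let $\mathsf h_I\eta$ be the integral over $\Delta^{q+1}$ of the pullback of $\eta$ by the map
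$$
\Delta^{q+1}\times\Delta^n\to\Delta^n,\qquad(u,t)\mapsto u_0v_{i_0}+\dots+u_qv_{i_q}+u_{q+1}t .
$$

\begin{theorem}[{Dupont \cite{D}; see also \cite[\S3]{Ge}}]\label{dupont}
With suitable signs, depending only on the dimension of $I$, the operator $\mathsf h\coloneqq\sum_I\pm\,\omega_I\wedge\mathsf h_I$ satisfies $d\mathsf h+\mathsf hd=1-\Pi$.
\end{theorem}

The formula shows that $\mathsf h$ commutes with restriction to faces and with permutations of the vertices. Since $\|\mathsf h_I\eta\|_\infty\le\|\eta\|_\infty/(q+1)!$, it also gives
\begin{equation}\label{hbound}
\|\mathsf h\eta\|_\infty\le 2\cdot8^n\|\eta\|_\infty .
\end{equation}

\section{Differential forms and the periodicity operator}

\begin{notation}
Let $\sigma=(g_0,\dots,g_n)$ and $N\coloneqq n+1$. Indices of vertices, of the $g_i$ and of tensor factors are read modulo $N$. A \emph{cyclic face} is a sequence of integers $I=(i_0,\dots,i_q)$ with $i_0<\dots<i_q<i_0+N$. We put $i_{-1}\coloneqq i_q-N$ and
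$$
(a_0\ot\cdots\ot a_n)_I\coloneqq\bigotimes_{j=0}^q\bigl(a_{i_{j-1}+1}\cdots a_{i_j}\bigr).
$$
The tuple $\sigma_I$ is defined in the same way. We let $\iota_I\colon\Delta^q\to\Delta^n$ be the affine map that sends $v_j$ to $v_{i_j}$.
\end{notation}

For $a\in E_\sigma$ we have $\|a_I\|_\ep\le\|a\|_\ep$ and $b(a_I)=\sum(-1)^ja_{I\setminus i_j}$. Rotating $I$ by one step multiplies both $[a_I]$ and $\omega_I$ by $(-1)^q$.

\subsection{Natural forms}

A \emph{natural form} is a family of smooth scalar forms $\eta_\sigma$ on $\Delta^n$, of a fixed degree, such that $\iota_I^*\eta_\sigma=\eta_{\sigma_I}$ for all $\sigma$ and all cyclic faces $I$. For $a\in E_\sigma$ consider the vector valued form
$$
W(a)\coloneqq\sum_I\omega_I\,[a_I].
$$
It satisfies $\iota_I^*W(a)=W(a_I)$ and $dW(a)=bW(a)$, where $b$ acts on the values. For natural forms $\eta$ and $\zeta$ we define
$$
T_\eta[a]\coloneqq\int_{\Delta^n}\eta_\sigma\wedge W(a)\qquad\text{and}\qquad H_{\eta,\zeta}[a]\coloneqq\int_{\Delta^n}\zeta_\sigma\wedge\mathsf h\bigl(\eta_\sigma\wedge W(a)\bigr).
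$$
These are well defined on classes of finite sums, because a rotation multiplies the orientation of $\Delta^n$ by $(-1)^n$. Their degrees are $-\deg\eta$ and $1-\deg\eta-\deg\zeta$.

\begin{proposition}\label{operators}
The following hold.
\begin{enumerate}
\item $T_\eta b=T_{d\eta}+(-1)^{\deg\eta}\,bT_\eta$.
\item If $\eta$ and $\zeta$ are closed and of even degree, then $T_{\eta\wedge\zeta}-T_\eta T_\zeta=bH_{\eta,\zeta}+H_{\eta,\zeta}b$.
\item Let $a\in E_\sigma$ and $\ep\ge0$. If $q$ denotes in each case the degree of the output, then
$$
\|T_\eta[a]\|_\ep\le C^N\frac{q!}{n!}\|\eta_\sigma\|_\infty\|a\|_\ep\quad\text{and}\quad\|H_{\eta,\zeta}[a]\|_\ep\le C^N\frac{q!}{n!}\|\eta_\sigma\|_\infty\|\zeta_\sigma\|_\infty\|a\|_\ep .
$$
\end{enumerate}
\end{proposition}

\begin{proof}
By naturality and Stokes' theorem, $T_\eta b[a]=\int d(\eta\wedge W(a))$. This gives (1). In the same way, under the hypotheses of (2),
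$$
H_{\eta,\zeta}b[a]=\int\zeta\wedge d\mathsf h(\eta\wedge W(a)),\qquad\text{while}\qquad bH_{\eta,\zeta}[a]=\int\zeta\wedge\mathsf hd(\eta\wedge W(a)).
$$
Since $\Pi(\eta\wedge W(a))=\sum_I\omega_I\,T_\eta[a_I]$, item (2) follows from Theorem~\ref{dupont}. The component of degree $q$ of $W(a)$ has norm at most $4^Nq!\|a\|_\ep$. So (3) follows from \eqref{comass} and \eqref{hbound}.
\end{proof}

\subsection{Periodic paths and connections}

Let
$$
\widetilde\Delta^n\coloneqq\{\theta\in\R^N:\theta_0\le\dots\le\theta_n\le\theta_0+1\},
$$
and put $\theta_{i+N}\coloneqq\theta_i+1$. The flow of $\xi\coloneqq\sum_{i=0}^n\partial/\partial\theta_i$ acts on $\widetilde\Delta^n$. The quotient is $\Delta^n$, with $t_i=\theta_{i+1}-\theta_i$. We lift $\iota_I$ to the map $\theta'\mapsto\theta$ given by $\theta_l=\theta'_j$ for $i_{j-1}<l\le i_j$.

\begin{definition}
An \emph{invariant form} is a family of smooth forms $\eta_\sigma$ on $\widetilde\Delta^n$, invariant under the flow of $\xi$, such that $\iota_I^*\eta_\sigma=\eta_{\sigma_I}$. A \emph{connection} is a real invariant one-form $\alpha$ with $\alpha(\xi)=1$.
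\end{definition}

The curvature $d\alpha$ of a connection and the difference of two connections descend to natural forms. The connection of \cite{K} and its curvature are
$$
\alpha_0\coloneqq\frac12\sum_{i=0}^nt_i\,(d\theta_i+d\theta_{i+1})\qquad\text{and}\qquad\Omega_0\coloneqq d\alpha_0=-\sum_{i=0}^nd\theta_i\wedge d\theta_{i+1}.
$$

Further invariant forms come from paths. Put $g\coloneqq g_0\cdots g_n$, $x_i\coloneqq g_0\cdots g_i$ for $0\le i\le n$, and $x_{i+N}\coloneqq gx_i$. A point $\theta$ defines the path
\begin{equation}\label{path}
x\colon\R\to G,\qquad x(t)\coloneqq x_i\quad\text{for }\theta_i\le t<\theta_{i+1}.
\end{equation}
It satisfies $x(t+1)=gx(t)$. The flow of $\xi$ translates time, and the paths of $(\sigma,\iota_I\theta')$ and $(\sigma_I,\theta')$ differ by a left translation of $G$. Therefore a smooth form defined in terms of the path alone, and unchanged by these two kinds of translation, is an invariant form.

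\subsection{The entire complex as a cone}

\begin{proposition}\label{cone}
There is a universal constant $c$ such that, with $S\coloneqq c\,T_{\Omega_0}$, the complex $X^\infty(\cE)$ is boundedly homotopy equivalent to the cone of $1-S\colon Y\to Y$.
\end{proposition}

\begin{proof}
On $D_n$ put $\pi\coloneqq\Sigma/N$. Let $\gamma$ be the inverse of $1-\lambda$ on $\ker\pi$, extended by zero on the image of $\pi$. It is a polynomial in $\lambda$ of norm $O(N)$. Let $\mathcal A$ be the subcomplex of the elements
$$
(0,y)+\partial(0,y')=\bigl((1-\lambda)y',\,y-b'y'\bigr)\qquad\text{with }\pi y=\pi y'=0 .
$$
Since $y'$ and $y$ are recovered boundedly from such an element, $\mathcal A$ is boundedly contractible. Modulo $\mathcal A$ we have $(x,y)\equiv(\pi x,\pi(y+b'\gamma x))$. So $(u,z)\mapsto(\pi u,\Sigma z)$ identifies $Y\oplus Y$ with a bounded linear complement of $\mathcal A$, and the quotient map is a bounded homotopy equivalence. The differential of the quotient is
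$$
(u,z)\mapsto(bu,\ u-Su-bz),\qquad\text{where }Su\coloneqq-\tfrac1{n-1}[b'\gamma b\pi u]\ \text{ for }u\in Y_n,\ n\ge2,
$$
and $S=0$ in lower degrees. This is Connes' periodicity operator. It commutes with $b$ because $\partial^2=0$.

It remains to compare $S$ with $T_{\Omega_0}$. Both are chain maps given by universal combinations of faces and rotations. So it suffices to compare them on the class $\Delta^n$ in the precyclic vector space spanned by the cyclic faces of $\Delta^n$, taken modulo $N$. The Connes complex of this space is the simplicial chain complex of $\Delta^n$. Call a chain \emph{equivariant} if the rotation of the vertices multiplies it by $(-1)^n$. Then $z_n\coloneqq(S-cT_{\Omega_0})(\Delta^n)$ is equivariant.

For $n=2$ the equivariant $0$-chains form a line, and $\int_{\Delta^2}\Omega_0\ne0$. Hence there is a $c$ with $z_2=0$. Let $n\ge3$ and assume that $z_{n-1}=0$. Then $z_n$ is a cycle of positive degree, so by averaging it bounds an equivariant $(n-1)$-chain. The rotation permutes the facets transitively, so this chain is a multiple of the boundary of $\Delta^n$. Thus $z_n=0$.
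\end{proof}

\section{Gibbs measures}

For a probability measure $\varpi$ on $G$ with finite first moment, put $\rho(y,\varpi)\coloneqq\sum_x\rho(y,x)\varpi(x)$, and let $\Ent(\varpi)\coloneqq-\sum\varpi\log\varpi\ge0$ be its entropy. We use Gibbs' inequality
\begin{equation}\label{gibbs}
-\log\sum_ye^{-f(y)}\le\sum_yf(y)\varpi(y)-\Ent(\varpi),
\end{equation}
in which equality holds when $\varpi$ is proportional to $e^{-f}$.

\begin{lemma}\label{radius}
Let $r\coloneqq\min_y\rho(y,\varpi)$. Then
$$
\frac r2-\log Z_0\le-\log\sum_ye^{-\rho(y,\varpi)}\le r\qquad\text{and}\qquad\Ent(\varpi)\le\frac r4+\log Z_0 .
$$
\end{lemma}

\begin{proof}
Let $y_0$ attain the minimum. We have $\rho(y,\varpi)\ge r$ and $\rho(y,\varpi)\ge\rho(y,y_0)-r$. Hence $\rho(y,\varpi)\ge r/2+\rho(y,y_0)/4$, which gives the first inequality. The second is clear. The third is \eqref{gibbs} for $f=\rho(\cdot,y_0)/4$.
\end{proof}

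Fix $g\in G$. A \emph{periodic family} is a measurable family $\nu=(\nu_t)_{t\in\R}$ of probability measures on $G$ with $\nu_{t+1}(gx)=\nu_t(x)$ and $\int_0^1\rho(1,\nu_t)\,dt<\infty$. Let $p_\tau(s)\coloneqq(4\pi\tau)^{-1/2}e^{-s^2/4\tau}$ be the heat kernel. We define
\begin{align*}
f^\tau_\nu(s,y)&\coloneqq\int_\R p_\tau(s-t)\rho(y,\nu_t)\,dt, & Z^\tau_\nu(s)&\coloneqq\sum_ye^{-f^\tau_\nu(s,y)},\\
(\Gamma^\tau\nu)_s(y)&\coloneqq e^{-f^\tau_\nu(s,y)}/Z^\tau_\nu(s), & F^\tau(\nu)&\coloneqq-\int_0^1\log Z^\tau_\nu(s)\,ds .
\end{align*}
Since $f^\tau_\nu(s+1,gy)=f^\tau_\nu(s,y)$, the family $\Gamma^\tau\nu$ is again periodic. We omit $\tau$ when it equals $1$.

\begin{lemma}\label{centre}
Let $R\ge1$, $F(\nu)\le R$ and $\mu\coloneqq\Gamma\nu$. There is $y_0\in G$ such that, for all $s\in[0,1]$,
$$
\rho(y_0,gy_0)\le CR,\quad\int_0^1\rho(y_0,\nu_t)\,dt\le CR,\quad\mu_s(y_0)\ge e^{-CR},\quad\sum_y\rho(y_0,y)^2\mu_s(y)\le CR^2 .
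$$
\end{lemma}

\begin{proof}
By Lemma~\ref{radius} there are $s_0\in[0,1]$ and $y_0$ with $f_\nu(s_0,y_0)\le CR$. Since $p_1$ is bounded below on $[-2,2]$, we get
$$
\int_0^1\bigl(\rho(y_0,\nu_t)+\rho(g^{-1}y_0,\nu_t)\bigr)dt=\int_0^2\rho(y_0,\nu_t)\,dt\le CR .
$$
This gives the first two inequalities. They imply $\int_i^{i+1}\rho(y_0,\nu_t)\,dt\le(1+|i|)CR$ for $i\in\Z$. Hence $f_\nu(s,y_0)\le CR$ for all $s\in[0,1]$. Consequently $e^{-CR}\le Z_\nu(s)\le Z_0$ and $f_\nu(s,y)\ge\rho(y_0,y)-CR$. So $\mu_s(y_0)\ge e^{-CR}$ and $\mu_s(y)\le e^{CR-\rho(y_0,y)}$. The last inequality follows by splitting the sum at $\rho(y_0,y)=2CR$.
\end{proof}

The next lemma shows that these bounds do not deteriorate when $\Gamma$ is iterated.

\begin{lemma}\label{monotone}
For all $j\ge1$ we have $F(\Gamma^j\nu)\le2F(\nu)+3\log Z_0$.
\end{lemma}

\begin{proof}
Put $\Ent(\nu)\coloneqq\int_0^1\Ent(\nu_t)\,dt$ and $\langle\mu,\nu\rangle\coloneqq\int_0^1\sum_yf_\nu(s,y)\mu_s(y)\,ds$. This pairing is symmetric, because $p_1$ is even and both families are periodic. For $\mu=\Gamma\nu$, two applications of \eqref{gibbs} give
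$$
F(\mu)-\Ent(\mu)\le\langle\nu,\mu\rangle-\Ent(\nu)-\Ent(\mu)=F(\nu)-\Ent(\nu).
$$
Hence $F(\Gamma^j\nu)-\Ent(\Gamma^j\nu)\le F(\nu)$. On the other hand, for every periodic family $\mu$, concavity of the entropy and Lemma~\ref{radius} give
$$
\Ent(\mu)\le\Ent(p_1*\mu)\le\tfrac12F(\mu)+\tfrac32\log Z_0 .
$$
The lemma follows from these two inequalities.
\end{proof}

\section{Connections with small curvature}

\begin{notation}
Fix $\sigma$ and write $\ell\coloneqq\ell(\sigma)$. We give covectors on $\widetilde\Delta^n$ the Euclidean norm
$$
\Bigl\|\sum c_i\,d\theta_i\Bigr\|^2\coloneqq\sum\frac{c_i^2}{(1+|g_i|)^2},
$$
and the tangent space $\R^N$ the dual norm. For a real form $\eta$ at a point, $\|\eta\|$ is the infimum of $\sum_k\|\eta_{k1}\|\cdots\|\eta_{kp}\|$ over all expressions $\eta=\sum_k\eta_{k1}\wedge\dots\wedge\eta_{kp}$ in terms of covectors. This norm is submultiplicative. For a subspace $U\subseteq\R^N$ with orthogonal projection $P$, we put $\|\eta\|_U\coloneqq\|P^*\eta\|$.
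\end{notation}

We have $\|\alpha_0\|\le1$ and $\|\Omega_0\|\le N$. If $\eta$ descends to $\Delta^n$, then
\begin{equation}\label{compare}
\|\eta\|_\infty\le4^N\prod_i(1+|g_i|)\,\sup_\theta\|\eta\|\le(4/\delta)^Ne^{\delta\ell}\sup_\theta\|\eta\| .
\end{equation}
Indeed, by Hadamard's inequality each of the at most $2^N$ coefficients of $\eta$ is bounded by $\|\eta\|\prod(1+|g_i|)$. On the slice $\theta_0=0$, a monomial $d\theta_{i_1}\wedge\dots\wedge d\theta_{i_p}$ equals $d\theta_{i_1}\wedge d(\theta_{i_2}-\theta_{i_1})\wedge\cdots$. Its factors are sums of disjoint sets of the $dt_i$, so its norm $\|\cdot\|_\infty$ is at most $2^p$.

Let $\nu^0_t$ be the point mass at $x(t)$, where $x$ is the path \eqref{path}, and let $\nu^j\coloneqq\Gamma^j\nu^0$. We abbreviate $f^\tau\coloneqq f^\tau_{\nu^0}$, $F^\tau\coloneqq F^\tau(\nu^0)$ and $F\coloneqq F^1$. All of these are functions of $\theta$, and $d$ always denotes the differential with respect to $\theta$. We have
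\begin{equation}\label{df}
\frac{\partial f^\tau}{\partial\theta_i}(s,y)=\sum_{k\in\Z}p_\tau(s-\theta_i-k)\bigl(\rho(y,g^kx_{i-1})-\rho(y,g^kx_i)\bigr),
\end{equation}
and each difference of distances is at most $|g_i|$ in absolute value. Hence $\|dF^\tau\|\le\sqrt N$. For $\tau\le1$, the periodizations of $p_\tau$ and $\sqrt\tau\,|p_\tau'|$ have integral at most $C$ and supremum at most $C\tau^{-1/2}$. Therefore
\begin{equation}\label{heat}
\int_0^1\sup_y\|df^\tau\|^2ds\le CN\tau^{-1/2}\qquad\text{and}\qquad\int_0^1\sup_y\|d\partial_sf^\tau\|^2ds\le CN\tau^{-3/2}.
\end{equation}

\begin{remark}
All the sums over $G$ below are smooth in $\theta$ and may be differentiated termwise. Indeed, fix $\sigma$ and let $\theta$, $s$ and $\tau>0$ vary in compact sets. Each Gibbs measure that occurs is $O(e^{-|y|})$. All derivatives of positive order of its potential are bounded uniformly in $y$. For $f^\tau$ this is seen as in \eqref{df}. For $f_{\nu^j}$ it follows by induction, since the derivatives of $(p_1*\nu^j)_s$ have total mass zero and finite first moment.
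\end{remark}

\subsection{Paths that are spread out}

\begin{lemma}\label{first}
For each $m\ge1$ there is an invariant one-form $\beta$ with $\beta(\xi)=F$ and
$$
\|\beta\|\le C(N+\ell),\qquad\|d\beta\|\le CN\bigl(1+\log m+\ell/m\bigr).
$$
\end{lemma}

\begin{proof}
Put $\tau_0\coloneqq m^{-2}$ and $\mu^\tau\coloneqq\Gamma^\tau\nu^0$, and define
$$
\beta'\coloneqq\int_{\tau_0}^1\!\int_0^1\sum_y\mu^\tau_s(y)\,d\partial_sf^\tau(s,y)\,ds\,d\tau\qquad\text{and}\qquad\beta\coloneqq F^{\tau_0}\alpha_0-\beta' .
$$
The integrand is periodic in $s$, so these forms are invariant. We have $\xi f^\tau=-\partial_sf^\tau$ and $\partial_s^2f^\tau=\partial_\tau f^\tau$. Moreover $\sum_y\mu^\tau_s\,\partial_\tau f^\tau=-\partial_\tau\log Z^\tau_{\nu^0}(s)$. Hence $\beta'(\xi)=F^{\tau_0}-F$, and so $\beta(\xi)=F$.

Since $d\mu^\tau_s=-\mu^\tau_s\bigl(df^\tau-\sum_y\mu^\tau_s\,df^\tau\bigr)$, the Cauchy--Schwarz inequality and \eqref{heat} give
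$$
\|\beta'\|\le C\sqrt N\int_{\tau_0}^1\tau^{-3/4}d\tau\le C\sqrt N\qquad\text{and}\qquad\|d\beta'\|\le CN\int_{\tau_0}^1\frac{d\tau}\tau\le CN\log m .
$$
Finally $\int_0^1\rho(x(s),x(s+u))\,ds\le|u|\ell$. So Lemma~\ref{radius} yields
$$
-\log Z_0\le F^{\tau_0}\le\int_0^1f^{\tau_0}(s,x(s))\,ds\le C\ell/m .
$$
The assertions follow, since $d\beta=dF^{\tau_0}\wedge\alpha_0+F^{\tau_0}\Omega_0-d\beta'$.
\end{proof}

\subsection{Paths that are concentrated}

The next lemma is the only place where the infinite order of $g$ is used.

\begin{lemma}\label{second}
For each $R\ge1$ there is a connection $\alpha'$ with the following properties at every point where $F\le2R$.
\begin{enumerate}
\item $\|\alpha'\|$ and $\|d\alpha'\|$ are at most $N(CR)^{CR}$.
\item There is a subspace $U\subseteq\R^N$ of codimension at most $CR^3$ such that $\|d\alpha'\|_U\le CN/R$.
\end{enumerate}
\end{lemma}

\begin{proof}
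Let $J\ge2$ be an integer, to be chosen in terms of $R$ and $Z_0$ only. No constant below depends on $J$. Put
$$
v(s,y)\coloneqq\int_\R p_1(s-t)\nu^J_t(y)\,dt,\qquad\zeta\coloneqq-\int_0^1\sum_y\partial_sv\,dv\;ds,\qquad Q\coloneqq\int_0^1\sum_y(\partial_sv)^2\,ds .
$$
The form $\zeta$ is invariant, and $\zeta(\xi)=Q$ because $\xi v=-\partial_sv$.

\smallskip
\emph{Step 1: a lower bound for $Q$.} Fix $y\in G$ and put $w(s)\coloneqq v(s,y)>0$. We have $w(s+i)=v(s,g^{-i}y)$, and the elements $g^{-i}y$ are distinct. Hence $\int_\R w\le1$ and $\int_\R(w')^2\le Q$. In particular $\inf w=0$, and so
$$
w(0)^{3/2}\le\tfrac32\int_\R\sqrt w\,|w'|\le\tfrac32\sqrt Q .
$$
Thus $Q>0$ everywhere, and $\alpha'\coloneqq\zeta/Q$ is a connection.

Now fix a point with $F\le2R$. By Lemma~\ref{monotone}, $F(\nu^j)\le CR$ for all $j\ge0$. Let $y_j$ be the element that Lemma~\ref{centre} provides for $\nu^j$. Then $\nu^J_t(y_{J-1})\ge e^{-CR}$ for $t\in[0,1]$. Taking $y=y_{J-1}$ above, we obtain
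\begin{equation}\label{Q}
Q\ge e^{-C_1R},
\end{equation}
where $C_1$ depends only on $Z_0$.

\smallskip
\emph{Step 2: the derivative of $\Gamma$ is a Hilbert--Schmidt operator.} For $j\ge1$ let $\mathcal H_j$ be the $L^2$ space of the probability measure $\nu^j_s(y)\,ds$ on $[0,1]\times G$. Define $L_j\colon\R^N\to\mathcal H_j$ by $L_ju\coloneqq(d\log\nu^j)(u)$. By \eqref{heat}, $\|L_1\|_{\HS}^2\le CN$. Differentiating $\nu^{j+1}=\Gamma\nu^j$ gives $L_{j+1}=K_jL_j$. Here $-K_j\colon\mathcal H_j\to\mathcal H_{j+1}$ is the integral operator with kernel
$$
\kappa\bigl((s,y),(t,x)\bigr)\coloneqq\sum_{i\in\Z}p_1(s-t-i)\,\rho(y,g^ix),
$$
followed by the orthogonal projection that subtracts the mean over $y$ for each $s$. Since $\rho(y_j,g^iy_j)\le|i|CR$, we have
$$
0\le\kappa\le C\bigl(R+\rho(y_j,y)+\rho(y_j,x)\bigr).
$$
By Lemma~\ref{centre}, the function $\rho(y_j,\cdot)$ has norm at most $CR$ in $\mathcal H_{j+1}$, and $\rho(y_{j-1},\cdot)$ has norm at most $CR$ in $\mathcal H_j$. The same lemma shows that both $y_j$ and $y_{j-1}$ have mean distance at most $CR$ from $\nu^j$, so $\rho(y_{j-1},y_j)\le CR$. Therefore
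\begin{equation}\label{K}
\|K_j\|_{\HS}\le CR\qquad\text{and}\qquad\|L_J\|^2_{\HS}\le N(CR)^{2J}.
\end{equation}
In particular $K_j$ has at most $CR^2$ singular values greater than $1/2$. So it has norm at most $1/2$ on a closed subspace $U_j\subseteq\mathcal H_j$ of codimension at most $CR^2$. Put
$$
U\coloneqq\ker dQ\cap\bigcap_{j=1}^{J-1}L_j^{-1}(U_j).
$$
For $u\in U$ we have $\|L_Ju\|\le2^{1-J}\|L_1u\|$. Hence
\begin{equation}\label{U}
\operatorname{codim}U\le CJR^2\qquad\text{and}\qquad\|L_J|_U\|_{\HS}^2\le C4^{-J}N .
\end{equation}

\smallskip
\emph{Step 3: the curvature.} For $u\in\R^N$ and every $s$, the functions $dv(u)$ and $d\partial_sv(u)$ have norm at most $C\|L_Ju\|$ in $\ell^1(G)$, and hence in $\ell^2(G)$. The function $\partial_sv$ has norm at most $C$. Since $d\zeta=-\int_0^1\sum_yd\partial_sv\wedge dv\;ds$, the Cauchy--Schwarz inequality gives
$$
\|\zeta\|+\|dQ\|\le C\|L_J\|_{\HS},\qquad\|d\zeta\|\le C\|L_J\|_{\HS}^2,\qquad\|d\zeta\|_U\le C\|L_J|_U\|_{\HS}^2 .
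$$
Let $J\ge2$ be the least integer with $4^J\ge Re^{C_1R}$. Then $J\le CR$. Since $d\alpha'=d\zeta/Q-dQ\wedge\zeta/Q^2$, item (1) follows from \eqref{Q} and \eqref{K}, and item (2) from \eqref{Q} and \eqref{U}.
\end{proof}

\subsection{The connections}

\begin{theorem}\label{connections}
There are connections $\alpha_m$, for $m\ge1$, whose curvatures $\Omega_m\coloneqq d\alpha_m$ have the following property. For all $\delta\in(0,1]$, all $\sigma$ and all $0\le j\le m$, at every point of $\widetilde\Delta^n$,
$$
\|\alpha_m\|\le C_\delta^{\,m+N}e^{\delta\ell}\qquad\text{and}\qquad\|\Omega_m^{\,j}\|\le C_\delta^{\,m+N}e^{\delta\ell}\,(j!)^{5/6}.
$$
\end{theorem}

\begin{proof}
Put $R\coloneqq m^{1/5}$, and let $\beta$ and $\alpha'$ be as in Lemmas~\ref{first} and~\ref{second}. Fix a smooth function $\chi\colon\R\to[0,1]$ that is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Then
$$
\alpha_m\coloneqq\chi(F/R)\,\frac\beta F+\bigl(1-\chi(F/R)\bigr)\alpha'
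$$
is a connection. The first term vanishes where $F\le R$, and the second where $F\ge2R$. By the two lemmas, $\|\alpha_m\|$ and $\|\Omega_m\|$ are at most
$$
B\coloneqq(N+\ell)^2(CR)^{CR}.
$$
Fix a point. Let $U$ be the kernel of $dF$, intersected with the subspace of Lemma~\ref{second} if $F\le2R$. Its codimension $r$ is at most $CR^3$, and
$$
\|\Omega_m\|_U\le\frac{CN}R\Bigl(1+\log m+\frac\ell m\Bigr)\le A\coloneqq CNm^{-1/6}\Bigl(1+\frac\ell m\Bigr).
$$
Write $\Omega_m=P^*\Omega_m+\Omega'$, where $P$ is the orthogonal projection onto $U$. The form $\Omega'$ has norm at most $2B$ and vanishes on $U$. So it lies in an ideal generated by $r$ covectors, and $(\Omega')^{r+1}=0$. Since $A\ge1/m$, the binomial formula gives
$$
\|\Omega_m^{\,j}\|\le\sum_{i\le r}\binom jiA^{j-i}(2B)^i\le2^jA^j(2Bm)^r .
$$
We have $N^j\le e^Nj!$, $\ j!\,m^{-j/6}\le(j!)^{5/6}$ and $(1+\ell/m)^m\le\delta^{-m}e^{\delta\ell}$. Hence $A^j\le C_\delta^{m+N}e^{\delta\ell}(j!)^{5/6}$. Moreover, using $a\log z\le\delta z+a\log(a/\delta)$ and $R^5=m$, we get
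$$
CR^3\log(2Bm)\le CR^3\log(N+\ell)+CR^4\log(CR)\le\delta(N+\ell)+C_\delta m .
$$
So both $B$ and $(2Bm)^r$ are at most $C_\delta^{m+N}e^{\delta\ell}$. Replacing $\delta$ by $\delta/2$ finishes the proof.
\end{proof}

\section{Entire cyclic homology of crossed products}

\subsection{The vanishing theorem}

\begin{theorem}\label{main}
For every $G$ and $(E_g)_{g\in G}$ as in Section~1, the complex $X^\infty(\cE)$ has a bounded contracting homotopy. Consequently $\HE_*(\cE)$ and $\HE^*(\cE)$ are computed by the finite order part $X^{\mathrm{fin}}(\cE)$.
\end{theorem}

\begin{proof}
For $m\ge0$ consider the natural forms $u_m\coloneqq\Omega_m^{\,m}$ and
$$
\vartheta_m\coloneqq(\alpha_{m+1}-\alpha_m)\wedge\sum_{j=0}^m\Omega_{m+1}^{\,j}\wedge\Omega_m^{\,m-j}+(\alpha_m-\alpha_0)\wedge\Omega_m^{\,m}.
$$
Then $u_0=1$, each $u_m$ is closed, and $d\vartheta_m=u_{m+1}-\Omega_0\wedge u_m$. By Proposition~\ref{operators},
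\begin{equation}\label{homotopies}
T_{u_{m+1}}-T_{\Omega_0}T_{u_m}=bM_m+M_mb\qquad\text{and}\qquad T_{u_{m+1}}-T_{u_m}T_{\Omega_0}=bM'_m+M'_mb,
\end{equation}
where $M_m\coloneqq T_{\vartheta_m}+H_{\Omega_0,u_m}$ and $M'_m\coloneqq T_{\vartheta_m}+H_{u_m,\Omega_0}$.

The forms $u_m$ and $\vartheta_m$ vanish on $\Delta^n$ unless $2m\le n$. So Theorem~\ref{connections} and \eqref{compare} show that, for every $\delta$,
$$
\|(u_m)_\sigma\|_\infty+\|(\vartheta_m)_\sigma\|_\infty\le C_\delta^Ne^{\delta\ell(\sigma)}(m!)^{5/6}\qquad\text{and}\qquad\|(\Omega_0)_\sigma\|_\infty\le C_\delta^Ne^{\delta\ell(\sigma)}.
$$
Let $\Theta_m$ stand for $T_{u_m}$, $M_m$ or $M'_m$. It maps $Y_n$ to $Y_q$, where $n-q$ is $2m$ or $2m+1$. By Proposition~\ref{operators}(3), for $\delta<\ep$ and $x_n\in Y_n$,
\begin{equation}\label{estimate}
\|\Theta_mx_n\|_{\ep-\delta}\le C_\delta^{n+1}(m!)^{5/6}\,\frac{q!}{n!}\,\|x_n\|_\ep .
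\end{equation}
This is first obtained for finite sums. It allows us to extend the operators, and the identities \eqref{homotopies}, by continuity. Suppose that $x$ satisfies \eqref{entire} with $K\ge1$. Since $n!\ge q!\,(m!)^2$, we get
$$
\|\Theta_mx_n\|_{\ep-\delta}\le(C_\delta K)^{q+2}\sqrt{q!}\cdot\frac{(C_\delta K)^{2m}}{(m!)^{1/6}} .
$$
The last factor remains summable over $m$ after multiplication by any geometric sequence. Hence, with $c$ as in Proposition~\ref{cone}, the series
$$
V\coloneqq\sum_{m\ge0}c^mT_{u_m},\qquad M\coloneqq\sum_{m\ge0}c^{m+1}M_m,\qquad M'\coloneqq\sum_{m\ge0}c^{m+1}M'_m
$$
converge absolutely in each degree and define bounded operators on $Y$. The operator $V$ is a chain map. Since $T_{u_0}$ is the identity, \eqref{homotopies} gives
$$
(1-S)V=1+bM+Mb\qquad\text{and}\qquad V(1-S)=1+bM'+M'b .
$$
Thus $1-S$ is a bounded homotopy equivalence, and its cone is boundedly contractible. The theorem follows from Proposition~\ref{cone}.
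\end{proof}

\begin{remark}
By \eqref{homotopies}, $S^m$ is homotopic to $c^mT_{u_m}$. So \eqref{estimate} bounds the powers of the periodicity operator on the infinite order part, for every group. It replaces the nilpotency of $S$ that is proved in \cite{Ec,Ji} for particular groups. The proof of Theorem~\ref{main} remains valid if $\sqrt{n!}$ in \eqref{entire} is replaced by $(n!)^a$, for any $0\le a<7/12$.
\end{remark}

\subsection{Consequences}

Let $f\colon G\times G\to\{z\in\mathbb C:|z|=1\}$ be a normalized $2$-cocycle. We let $\cE^f$ denote the algebra obtained from the products $a*a'\coloneqq f(g,h)aa'$, for $a\in E_g$ and $a'\in E_h$.

\begin{corollary}\label{twist}
Let $G$ be torsion-free. Then $\HE_*(\cE)$ and $\HE^*(\cE)$ are computed by the chains supported on the tuples with $g_0\cdots g_n=1$. Moreover, for every $f$ there are canonical isomorphisms
$$
\HE_*(\cE^f)\simeq\HE_*(\cE)\qquad\text{and}\qquad\HE^*(\cE^f)\simeq\HE^*(\cE).
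$$
\end{corollary}

\begin{proof}
The first assertion is Theorem~\ref{main}. Let $(w_g)$ be the standard basis of the twisted group algebra of $f$. If $g_0\cdots g_n=1$, then $w_{g_0}\cdots w_{g_n}$ is a scalar of modulus one. It does not change when the factors are rotated, because a rotation conjugates it. Multiplication by this scalar on $E_\sigma$ is an isometry that commutes with $\lambda$ and carries the faces of $\cE^f$ to those of $\cE$. So $X^{\mathrm{fin}}(\cE^f)\simeq X^{\mathrm{fin}}(\cE)$.
\end{proof}

Note that $f$ need not be deformable to the trivial cocycle.

We say that a multilinear form $\varphi$ on $\bigoplus E_g$ has \emph{subexponential growth} if, for every $\ep>0$, its norm on $E_\sigma$ is $O(e^{\ep\ell(\sigma)})$.

\begin{corollary}\label{cocycles}
Let $\varphi$ be a cyclic cocycle on $\bigoplus E_g$, of any degree and of subexponential growth. If $\varphi$ is supported on tuples whose product has infinite order, then its class in $\HE^*(\cE)$ is zero. In particular $\varphi$ pairs trivially with every idempotent or invertible matrix over the unitization of $\cE$.
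\end{corollary}

\begin{proof}
If $\varphi$ has degree $n$, then $(x,y)\mapsto\varphi(x_n)$ is a bounded cocycle on $X^\infty(\cE)$. By Theorem~\ref{main} it is a coboundary. The Chern characters of idempotent and invertible matrices over a Banach algebra are entire cycles \cite{C,M}.
\end{proof}

Our last consequence is the $\ell^1$-Bass conjecture with coefficients. Recall that a trace is determined by its restrictions to the $E_g$.

\begin{corollary}
Assume that $E^0$ is unital, with unit in $E_1$. If a bounded trace on $E^0$ vanishes on $E_g$ for every $g$ of finite order, then it vanishes on $K_0(E^0)$. In particular, if $G$ is torsion-free, the map on $K_0(E^0)$ induced by a bounded trace depends only on the restriction of the trace to $E_1$.
\end{corollary}

\begin{proof}
Let $e$ be an idempotent matrix over $E^0$, and let $a$ be a finitely supported matrix close to $e$. Then $\|a^2-a\|_0<1/4$, and hence $\|a^2-a\|_\ep<1/4$ for some $\ep>0$. The binomial series defines the idempotent
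$$
e'\coloneqq\tfrac12+\bigl(a-\tfrac12\bigr)\bigl(1+4(a^2-a)\bigr)^{-1/2}
$$
over $E^\ep$. If $a$ is close enough to $e$, then $e'$ is close to $e$ over $E^0$, and so it is conjugate to $e$. Now apply Corollary~\ref{cocycles} in degree zero.
\end{proof}

\begin{thebibliography}{GGV}

\bibitem[AB]{AB} M. F. Atiyah and R. Bott, \emph{The moment map and equivariant cohomology}, Topology \textbf{23} (1984), 1--28.

\bibitem[BV]{BV} N. Berline and M. Vergne, \emph{Z\'eros d'un champ de vecteurs et classes caract\'eristiques \'equivariantes}, Duke Math. J. \textbf{50} (1983), 539--549.

\bibitem[BCM]{BCM} A. J. Berrick, I. Chatterji and G. Mislin, \emph{From acyclic groups to the Bass conjecture for amenable groups}, Math. Ann. \textbf{329} (2004), 597--621.

\bibitem[B]{B} D. Burghelea, \emph{The cyclic homology of the group rings}, Comment. Math. Helv. \textbf{60} (1985), 354--365.

\bibitem[C]{C} A. Connes, \emph{Entire cyclic cohomology of Banach algebras and characters of $\theta$-summable Fredholm modules}, $K$-Theory \textbf{1} (1988), 519--548.

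\bibitem[D]{D} J. L. Dupont, \emph{Simplicial de Rham cohomology and characteristic classes of flat bundles}, Topology \textbf{15} (1976), 233--245.

\bibitem[Ec]{Ec} B. Eckmann, \emph{Cyclic homology of groups and the Bass conjecture}, Comment. Math. Helv. \textbf{61} (1986), 193--202.

\bibitem[EM]{EM} A. Engel and M. Marcinkowski, \emph{Burghelea conjecture and asymptotic dimension of groups}, J. Topol. Anal. \textbf{12} (2020), 321--356.

\bibitem[FT]{FT} B. L. Feigin and B. L. Tsygan, \emph{Additive $K$-theory}, Lecture Notes in Math. \textbf{1289}, Springer, 1987, 67--209.

\bibitem[Ge]{Ge} E. Getzler, \emph{Lie theory for nilpotent $L_\infty$-algebras}, Ann. of Math. \textbf{170} (2009), 271--301.

\bibitem[GJ]{GJ} E. Getzler and J. D. S. Jones, \emph{The cyclic homology of crossed product algebras}, J. Reine Angew. Math. \textbf{445} (1993), 161--174.

\bibitem[Gr]{Gr} M. Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES \textbf{56} (1982), 5--99.

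\bibitem[GGV]{GGV} J. A. Guccione, J. J. Guccione and C. Valqui, \emph{(Co)homology of crossed products in weak contexts}, arXiv preprint, 2018.

\bibitem[Ji]{Ji} R. Ji, \emph{Nilpotency of Connes' periodicity operator and the idempotent conjectures}, $K$-Theory \textbf{9} (1995), 59--76.

\bibitem[JOR]{JOR} R. Ji, C. Ogle and B. Ramsey, \emph{Relatively hyperbolic groups, rapid decay algebras, and a generalization of the Bass conjecture}, J. Noncommut. Geom. \textbf{4} (2010), 83--124.

\bibitem[K]{K} M. Kontsevich, \emph{Intersection theory on the moduli space of curves and the matrix Airy function}, Comm. Math. Phys. \textbf{147} (1992), 1--23.

\bibitem[M]{M} R. Meyer, \emph{Local and analytic cyclic homology}, EMS Tracts in Mathematics \textbf{3}, 2007.

\bibitem[N]{N} V. Nistor, \emph{Group cohomology and the cyclic cohomology of crossed products}, Invent. Math. \textbf{99} (1990), 411--424.

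\bibitem[O]{O} OpenAI, preprints on the Bass trace conjecture and the $\ell^1$-Bass conjecture, 2026 (cited from memory).

\bibitem[P]{P} M. Puschnigg, \emph{New holomorphically closed subalgebras of $C^*$-algebras of hyperbolic groups}, Geom. Funct. Anal. \textbf{20} (2010), 243--259.

\end{thebibliography}

\end{document}
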